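# Mean-field behavior for nearest-neighbor percolation in $d>9$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We establish the infrared bound for nearest-neighbor bond percolation on $\mathbb Z^{10}$. This lowers the threshold $d\ge 11$ of Fitzner and van der Hofstad to $d\ge10$. In dimension ten we also obtain the triangle condition, the exponents $\gamma=\beta=1$ and $\delta=2$, the bound $\tau_{p_c}(x)\le C|x|^{-8}$, and the estimate $19p_c\le1.0124$. The proof rests on a non-backtracking differential inequality and on a pointwise majorant of the two-point function with a tractable Fourier transform. It is not computer-assisted: its numerical input is a table of ten return probabilities of simple random walk.

## 1 Introduction

### 1.1 Motivation

Percolation on $\mathbb Z^d$ is expected to have mean-field exponents whenever $d>6$. Using the lace expansion, Hara and Slade proved this for sufficiently spread-out models, and for the nearest-neighbor model in $d\ge19$ [HS90, HS94]. Fitzner and van der Hofstad [FH] reached $d\ge11$ with a computer-assisted non-backtracking lace expansion. They report that their analysis breaks down in $d=10$, where the weighted diagrams become too large.

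The dimensions $7\le d\le10$ have remained open. The random walk approach of Duminil-Copin, Markar, Panis and Slade [DMPS] treats spread-out percolation. Blanc-Renaudie [BR] shows that mean-field behavior in a given $d>6$ can be certified by a finite computation if it is true, but does not carry out such a computation.

This paper settles $d=10$. We first prove the triangle condition by an argument that tolerates an error in the exponents and allows the weighted diagrams to grow. The lace expansion enters afterwards, when we need only finiteness of its weighted diagrams. We do not resolve $d=7,8,9$.

### 1.2 Model

Under $\mathbb P_p$, the nearest-neighbor bonds of $\mathbb Z^d$ are independently occupied with probability $p$. Write $\mathscr C(x)$ for the cluster of $x$, and set
$$\tau_p(x)=\mathbb P_p(0\leftrightarrow x),\qquad \chi(p)=\sum_x\tau_p(x),\qquad p_c=\sup\{p:\chi(p)<\infty\}.$$
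Let $\hat f(k)=\sum_xf(x)\mathrm e^{ik\cdot x}$, let $\star$ denote convolution, and let $\delta_0$ be the unit mass at $0$. An integral without a differential is an average over $k\in[-\pi,\pi]^d$. We put
$$D(x)=\tfrac1{2d}\mathbf 1_{\{|x|=1\}},\qquad a(k)=1-\hat D(k),\qquad \tilde\tau=2dp\,D\star\tau,$$
and usually omit $p$. *Symmetric* means invariant under the lattice symmetries fixing $0$.

We use Russo's formula, the BK inequality and the following standard facts [AN, Gri]. For $p<p_c$, the function $\tau_p$ decays exponentially, locally uniformly in $p$, which justifies the termwise differentiations below. Further, $\hat\tau\ge0$ and $\tau\le\delta_0+\tilde\tau$. As $p\uparrow p_c$, we have $\chi\uparrow\infty$ and $\tau_p\uparrow\tau_{p_c}$. Constants $C$ do not depend on $p$.

### 1.3 Results

**Theorem 1.1 (Infrared bound).** *For every $d\ge10$ there are $A_1,A_2<\infty$ such that, for all $p<p_c$ and all $k$,*
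$$\hat\tau_p(k)\le\frac{A_1}{\chi(p)^{-1}+p[1-\hat D(k)]},\qquad \hat\tau_p(k)\le\frac{A_2}{1-\hat D(k)}.$$
*The bounds also hold at $p_c$ for almost every $k$, with $\hat\tau_{p_c}$ defined in $L^2$.*

The cases $d\ge11$ are [FH, Theorem 1.1]. **From now on $d=10$.**

**Theorem 1.2 (Critical value and diagrams).** *We have $19p_c\le1.0124$, $\tau_{p_c}^{\star3}(0)\le1.41$ and $\tau_{p_c}^{\star4}(0)<\infty$.*

For comparison, simulations give $19p_c\approx1.00876$ [Gra]. By [AN, BA], finiteness of $\tau_{p_c}^{\star3}(0)$ has the following consequence.

**Corollary 1.3 (Critical exponents).** *In the bounded-ratio sense, $\chi(p)\asymp(p_c-p)^{-1}$ for $p<p_c$, $\mathbb P_p(|\mathscr C(0)|=\infty)\asymp p-p_c$ for $p>p_c$, and $\mathbb P_{p_c}(|\mathscr C(0)|\ge n)\asymp n^{-1/2}$.*

Hara's passage from $k$-space to $x$-space [H] requires $d\ge11$, so we prove the next result directly.

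**Theorem 1.4 (Decay in $x$-space).** *There is $C<\infty$ such that $\tau_{p_c}(x)\le C|x|^{-8}$ for all $x\neq0$.*

**Corollary 1.5 (Asymptotics and one-arm exponent).** *There is $A>0$ with $\tau_{p_c}(x)=(A+o(1))|x|^{-8}$. The critical probability that $\mathscr C(0)$ reaches Euclidean distance $r$ is of order $r^{-2}$.*

Corollary 1.5 uses the preprint [BR]. None of the other results relies on unpublished work.

## 2 Overview of the proof

### 2.1 Philosophy of the proof

The proof has four parts:

- (a) a two-sided differential inequality for $\tau$;
- (b) a majorant of $\tau$ that satisfies an approximate infrared bound;
- (c) a bootstrap that keeps the error in (a) small up to $p_c$;
- (d) the lace expansion, which turns the resulting bounds into the infrared bound.

We use the parameters
$$t=\frac{20p}{1+p},\qquad \kappa=(1+p)^2,\qquad \lambda=\frac{1+p^2}{(1-p)^2},\qquad K=\lambda D-(\lambda-1)\delta_0 .$$
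A dot denotes $d/dt$. Note that $20\,dp=\kappa\,dt$, that $\hat K=1-\lambda a\le\hat D$, and that $t=1$ corresponds to $p_0=1/19\le p_c$. Two diagrams recur:
$$S=(D^{\star2}\star\tau^{\star4})(0)=\int\hat D^2\hat\tau^4,\qquad M=(D^{\star4}\star\tau^{\star6})(0)=\int\hat D^4\hat\tau^6 .$$

### 2.2 Part (a): The differential inequality

Let $n_m$ count the closed $m$-step walks from $0$ that are non-backtracking when read cyclically, and let $\mathcal N(p)=\sum_{m\ge4}n_mp^m$.

**Proposition 2.1.** *For $p<p_c$ there is a symmetric $H=H_p\ge0$ such that, pointwise,*
$$\tau\star(K-H)\star\tau\ \le\ \dot\tau\ \le\ \tau\star K\star\tau. \tag{2.1}$$
*The sums $h=\sum_xH(x)$ and $W=\sum_x|x|^2H(x)$ are continuous in $p$. Moreover:*

1. *$H(x)\le\kappa\,\tau(x)(D\star\tau^{\star2})(x)$;*
2. *$h/\kappa\le\frac1{40}(p\mathcal N)''$ for $p<p_0$, where primes denote $d/dp$;*
3. *the increment of $h/\kappa$ over any interval is at most $3\int\kappa S\,dt$ over that interval.*

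Summing (2.1) gives
$$(1-h)\chi^2\le\dot\chi\le\chi^2. \tag{2.2}$$

### 2.3 Part (b): The majorant

Let $\sigma=\int_0^t\chi\,dt$. By (2.2), $d\sigma\ge d\log\chi$, so $\chi\le\mathrm e^\sigma$. Define $q=1-\hat D\hat\tau/\chi$, and define $U$ by
$$\hat U=\exp\int_0^t\hat K\hat\tau\,dt .$$

**Proposition 2.2.** *Let $\ell$ be piecewise continuous on a subcritical interval $[0,t_1]$, with $2h\le\ell\le\frac14$. Put $\Lambda=\int_0^t\ell\,d\log\chi$. Suppose that at each time in this interval one of the following holds:*
$$\text{(A)}\quad W\le h+\lambda-1;\qquad\qquad \text{(B)}\quad h\le\lambda-1\ \text{ and }\ W\le(\ell-2h)\chi\mathrm e^{-\Lambda}.$$
*Then, on $(0,t_1]$, we have $\tau\le U$ pointwise, and $\hat U\le1$ where $\hat D\le0$. Where $0<\hat D<1$,*
$$\frac1q\le\frac43+\frac{\mathrm e^\Lambda}{a\chi},\qquad \hat U\le\frac1{\mathrm e^{-\sigma}+a/\alpha}, \tag{2.3}$$
*with $\alpha=\alpha(t)$ satisfying*
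$$1\le\alpha\le\frac{\mathrm e^\Lambda(\chi\mathrm e^{-\sigma})^{3/4}}{1-1/\chi}. \tag{2.4}$$

### 2.4 Part (c): The bootstrap

**Proposition 2.3.** *The hypotheses of Proposition 2.2 can be met on all of $[0,p_c)$. For every $p<p_c$,*
$$h\le0.096,\qquad t\le1+\tfrac1{85.5},\qquad \tau^{\star3}(0)\le1.41,\qquad \int\hat\tau^4\le C,$$
$$(D\star\tau^{\star3})(0)\le0.289,\qquad (D\star\tau^{\star3})(x)\le0.174\quad(x\ne0). \tag{2.5}$$

Theorem 1.2 follows by monotone convergence. From (2.2) we also get $\chi\asymp(p_c-p)^{-1}$.

### 2.5 Part (d): The lace expansion

**Proposition 2.4.** *Let $\frac1{20}\le p<p_c$.*

1. *There is a symmetric $\Pi_p$ with $\tau=\Pi\star(\delta_0+\tilde\tau)$ and $\sum_x(1+|x|)^{5/2}|\Pi(x)|\le C$.*
2. *For each $a_0>0$, we have $\hat\tau(k)\le C(a_0)\chi^{0.61}$ whenever $a(k)\ge a_0$.*

### 2.6 Completion of the proof of Theorem 1.1

Since $\hat\tau\le\chi$, it suffices to bound $a\hat\tau$. We have $\frac d{dp}\tau\le20D\star\tau^{\star2}$, and the right side is bounded in $\ell^2$ by Proposition 2.3. Hence
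$$\|\hat\tau_{p_c}-\hat\tau_p\|_2\le C/\chi(p),\qquad \hat\tau_{p_c}\in L^4. \tag{2.6}$$
In particular, the statement at $p_c$ follows from the one below $p_c$.

Suppose that $a(k_n)\hat\tau_{p_n}(k_n)\to\infty$, so that $p_n\to p_c$. Put $F_n=1-20p_n\hat D\hat\Pi_{p_n}$, which satisfies $\hat\tau_{p_n}F_n=\hat\Pi_{p_n}$. By Proposition 2.4(1), along a subsequence $k_n\to k_0$, while $\hat\Pi_{p_n}\to\hat\Pi$ and $F_n\to F$ in $C^2$. The limit $\Pi$ has a finite absolute moment of order $5/2$, and $\hat\tau_{p_c}F=\hat\Pi$ almost everywhere.

Necessarily $F(k_0)=0$, and so $\hat\Pi(k_0)\neq0$. As $\hat\tau_{p_c}\ge0$, the function $F$ does not change sign near $k_0$. Thus $|F(k)|\le C|k-k_0|^2$, and $\hat\tau_{p_c}(k)\ge C^{-1}|k-k_0|^{-2}$ near $k_0$.

If $k_0\ne0$, consider the ball of radius $\chi(p)^{-0.31}$ about $k_0$, with $p$ close to $p_c$. On it, Proposition 2.4(2) gives $\hat\tau_{p_c}-\hat\tau_p\ge C^{-1}\chi^{0.62}$. Then $\|\hat\tau_{p_c}-\hat\tau_p\|_2^2\ge C^{-1}\chi^{1.24-3.1}$, which contradicts (2.6).

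If $k_0=0$, symmetry shows that the Hessian of $F$ at $0$ is $s$ times the identity, with $s\ge0$. If $s=0$, then $|F(k)|\le C|k|^{5/2}$, so $\hat\tau_{p_c}^4\ge C^{-1}|k|^{-10}$ near $0$, contradicting (2.6). If $s>0$, we use $F_n(0)=(1+20p_n\chi(p_n))^{-1}>0$ and $\nabla F_n(0)=0$. They give $F_n(k)\ge s|k|^2/4$ on a fixed neighborhood of $0$ for large $n$, contradicting the choice of $k_n$. ∎

### 2.7 Relations to the literature

Differential inequalities for $\chi$ originate with Aizenman and Newman [AN]. The closest work to parts (a) and (b) is [DMPS]. It starts from pointwise inequalities of the shape (2.1) with the simple random walk kernel. It measures the error by the mass and the rescaled second moment of $H$, and accepts a loss in the exponents.

The idea of comparing with non-backtracking walk is central to [FH]. The idea of starting at $p=1/(2d-1)$ and controlling the rest of the way by Russo's formula is due to Hara and Slade, as described in [FH, Section 2.7]. Our diagrammatic estimates follow [HS90, BCHSS]. The convergence ratio in Section 7.1 is a variant of a refinement by Hara reported in [FH, Section 7].

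The ingredients introduced here are the kernel $K$ in both halves of (2.1), the majorant $U$, and the deduction of the infrared bound without smallness of weighted diagrams.

## 3 The differential inequality

This section proves Proposition 2.1. Fix a directed bond $b=(u,v)$. A superscript $b$ means that this bond is deleted. Put
$$g_u(x)=\mathbb P^b(u\leftrightarrow x),\qquad g_v(x)=\mathbb P^b(v\leftrightarrow x),\qquad g_{uv}(x)=\mathbb P^b(u\leftrightarrow x,\ v\leftrightarrow x).$$
Let $\tau^A(v,y)$ be the probability of an occupied path from $v$ to $y$ with no vertex in $A$. Russo's formula gives $\frac d{dp}\tau(y-x)=\sum_b\pi_b(x,y)$, where
$$\pi_b(x,y)=\mathbb P^b(x\leftrightarrow u,\ v\leftrightarrow y,\ u\not\leftrightarrow v)=\mathbb E^b\big[\mathbf 1_{\{x\in\mathscr C(u)\}}\tau^{\mathscr C(u)}(v,y)\big]. \tag{3.1}$$

We have $\tau(\cdot-u)=g_u+p(g_v-g_{uv})$, and likewise with $u,v$ exchanged. Therefore
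$$\bar g_u:=\frac{\tau(\cdot-u)-p\,\tau(\cdot-v)}{1-p^2}=g_u-\frac p{1+p}\,g_{uv}. \tag{3.2}$$
Define $\bar g_v$ in the same way. Multiplying out gives
$$\sum_b\bar g_u(x)\bar g_v(y)=\frac{20}\kappa(\tau\star K\star\tau)(y-x). \tag{3.3}$$

**Upper bound.** By (3.1), $\pi_b(x,y)\le(g_u-g_{uv})(x)\,g_v(y)$. Symmetrically, $\pi_b(x,y)\le g_u(x)(g_v-g_{uv})(y)$. Since $p/(1+p)\le\frac12$, the average of these two bounds is at most $\bar g_u(x)\bar g_v(y)$. Now use (3.3).

**Lower bound.** Take two independent configurations with law $\mathbb P^b$, and let $\mathscr C$ be the cluster of $u$ in the first. By (3.1), $g_u(x)g_v(y)-\pi_b(x,y)$ is the probability that $x\in\mathscr C$ and that, in the second configuration, $v$ is joined to $y$ but only by paths meeting $\mathscr C$.

On this event, choose such a self-avoiding path and let $z$ be its first vertex in $\mathscr C$. In the first configuration, choose a self-avoiding path from $u$ to $z$, and a path from $x$ stopped when it first hits that path, at $w$ say.

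Let $\mathcal T_b(w,z)$ be the following event: some self-avoiding path from $u$ to $v$ avoids $b$, visits $w$ no later than $z$, and is occupied in the first configuration up to $z$ and in the second after $z$. We have shown that $\mathcal T_b(w,z)$ occurs disjointly from $x\leftrightarrow w$ in the first configuration and $z\leftrightarrow y$ in the second. By BK,
$$\pi_b(x,y)\ge g_u(x)g_v(y)-\sum_{w,z}\tau(w-x)\,\mathbb P(\mathcal T_b(w,z))\,\tau(y-z).$$
Since $g_u\ge\bar g_u\ge0$ and $g_v\ge\bar g_v\ge0$, this proves (2.1) with
$$H(z-w)=\frac\kappa{20}\sum_b\mathbb P(\mathcal T_b(w,z)).$$

**Properties of $H$.** Property 1 is BK. By translation invariance and symmetry, $h/\kappa=\sum_{w,z}\mathbb P(\mathcal T_{(0,e)}(w,z))$ for any unit vector $e$.

A path in $\mathcal T_b$ with $m-1$ steps closes through $b$ to a walk counted by $n_m$. It admits $\binom{m+1}2$ choices of $(w,z)$. So $20h/\kappa\le\sum_m\binom{m+1}2n_mp^{m-1}$, which is property 2.

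For property 3, apply Russo's formula to $\mathcal T_b(w,z)$ in a finite box. An occupied pivotal bond lies on one of the three segments of the path and splits it in two. By BK, the $p$-derivative summed over $w,z$ is at most $60(D\star\tau^{\star4})(e)=60S$. Integrate and let the box grow. This also shows that $H(x)$ is continuous in $p$. Dominated convergence then gives the continuity of $h$ and $W$. ∎

## 4 The majorant

This section proves Proposition 2.2.

**Domination.** As $h\le\frac18$, (2.2) gives $t\le\frac87$, and hence $\lambda\ge20p(\lambda-1)$. Since $\tau\le\tilde\tau$ off the origin, $K\star\tau\ge0$ off the origin. The convolution exponential $E_{s,t}=\exp^\star(\int_s^tK\star\tau\,dt)$ is therefore nonnegative. By (2.1),
$$\partial_s(E_{s,t}\star\tau_s)=E_{s,t}\star(\dot\tau-K\star\tau\star\tau)_s\le0,$$
where subscripts denote time. Thus $\tau_t\le E_{0,t}=U_t$.

Put $V=\chi q=\chi-\hat D\hat\tau$ and $Z=\exp\int_0^tV\,dt$. Then
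$$\hat U\le\exp\int_0^t\hat D\hat\tau\,dt=\mathrm e^\sigma/Z. \tag{4.1}$$
This settles the case $\hat D\le0$. From now on fix $k$ with $0<\hat D<1$, so that $a\le q\le1$.

**Growth of $V$.** The function $\phi=\dot\tau-\tau\star(K-H)\star\tau$ is nonnegative, so $\hat\phi(0)\ge\hat D\hat\phi(k)$. Write
$$\hat K-\hat H=(1-h)\hat D+\mathcal E,\qquad \mathcal E=h-\hat H(k)-(\lambda-1+h)a .$$
Then $\dot V\ge(1-h)(\chi^2-\hat D^2\hat\tau^2)-\mathcal E\hat D\hat\tau^2$, that is,
$$\frac{d\log V}{d\sigma}\ge2-2h-q+hq-\frac{\mathcal E}{\hat D}\,\frac{(1-q)^2}q. \tag{4.2}$$

Let $\omega=\int_0^t(1-\ell)\,d\sigma$. As $\ell\le\frac14$ and $d\sigma\ge d\log\chi$,
$$\mathrm e^{-\omega}\le\chi^{-1}\mathrm e^\Lambda(\chi\mathrm e^{-\sigma})^{3/4}\le\chi^{-1}\mathrm e^\Lambda. \tag{4.3}$$
Set $Y=(1/q-\frac43)\mathrm e^\omega$. We claim that, at any time when $Y\le1/a$,
$$\frac{d\log V}{d\sigma}\ge2-\ell-q. \tag{4.4}$$

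By symmetry, $\hat H(k)=\sum_xH(x)\prod_i\cos(k_ix_i)$. Also $1-\prod_i\cos(k_ix_i)\le\sum_ix_i^2(1-\cos k_i)$. Hence $h-\hat H(k)\le\min(Wa,2h)$.

Under (A) this gives $\mathcal E\le0$, and (4.4) follows. Under (B) we have $\mathcal E\le\min(Wa,2h)-2ha$. Since $\min(Wa,2h)\le\hat D\cdot Wa+a\cdot2h$, we get $\mathcal E/\hat D\le\min(Wa,2h)$. There are two cases.

- If $q\ge\frac35$, then $2h(1-q)^2/q\le hq$, and (4.4) follows.
- If $q<\frac35$, then $(1-q)^2/q\le1/q-\frac75\le\mathrm e^{-\omega}/a$. The last term of (4.2) then costs at most $W\mathrm e^{-\omega}\le\ell-2h$.

This proves the claim.

**Integration.** Since $d\log\chi\le d\sigma$, (4.4) implies
$$\frac d{d\sigma}\frac1q\le1-\frac{1-\ell}q\le-(1-\ell)\Big(\frac1q-\frac43\Big).$$
So $Y$ is nonincreasing as long as $Y\le1/a$. It starts at $1/a-\frac43$, so $Y\le1/a$ and (4.4) hold throughout. With (4.3), this gives the first bound in (2.3).

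Next, (4.4) says that $d\log(VZ)/d\sigma\ge2-\ell$, and initially $VZ=a$. Thus
$$\frac{dZ}{d\sigma}=\frac{VZ}\chi\ge a\mathrm e^\sigma R,\qquad R=\mathrm e^\omega/\chi .$$
The function $R$ starts at $1$ and is nonincreasing, because $d\log R/d\sigma\le h-\ell\le0$. Hence $Z\ge1+aR(\mathrm e^\sigma-1)$. By (4.1), the second bound in (2.3) holds with $1/\alpha=R(1-\mathrm e^{-\sigma})$. Finally, (4.3) gives (2.4). ∎

## 5 Initialization of the bootstrap

### 5.1 Simple random walk computations

Let $P_m=D^{\star m}(0)$. Then $P_{2n}=\binom{2n}nw_n/20^{2n}$, where $\sum_nw_nz^n/n!^2=(\sum_nz^n/n!^2)^{10}$. Logarithmic differentiation gives
$$w_0=1,\qquad nw_n=\sum_{j=1}^n(11j-n)\binom nj^2w_{n-j}.$$
This yields the following values, rounded to three decimals.

| $m$ | 2 | 4 | 6 | 8 | 10 | 12 | 14 | 16 | 18 | 20 |
|---|---|---|---|---|---|---|---|---|---|---|
| $10^6P_m$ | 50000 | 7125 | 1606.25 | 480.895 | 175.516 | 74.220 | 35.162 | 18.227 | 10.159 | 6.009 |

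**Lemma 5.1.** *For all $m\ge2$, $P_m\le28m^{-5}$.*

*Proof.* By the table we may assume that $m\ge22$ is even. Grouping the coordinates into five pairs gives
$$\sum_mP_m\frac{(5y)^m}{m!}=\varphi(y)^5,\qquad \varphi(y)=\sum_{n\text{ even}}\binom n{n/2}^2\frac{y^n}{4^nn!}.$$
Wallis' inequality states that $\binom n{n/2}^24^{-n}\le2/(\pi(n+\frac12))$. With a direct check at $n=0$, it shows that $\varphi$ is coefficientwise at most $\frac2\pi(y^{-1}\sinh y+\frac87y^{-2}\cosh y)$.

A product of five factors $\sinh y$ or $\cosh y$ has $n$th coefficient at most $(5^n+5\cdot3^n+10)/(16\,n!)$. For $n\ge27$ this is below $1.0001\cdot5^n/(16\,n!)$. Expanding the fifth power gives
$$P_m\le2.0002\Big(\frac5\pi\Big)^5\frac{m!}{(m+5)!}\Big(1+\frac{40}{7(m+6)}\Big)^5\le\frac{20.43}{m^5}\Big(\frac{m(m+11.72)}{(m+2.95)(m+6)}\Big)^5.$$
For $m\ge22$ the last bracket is at most $1.064$, and $20.43\cdot1.064^5<28$. ∎

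Put $\Sigma_n=\int\hat D^2a^{-n}=\sum_{m\ge2}\binom{m+n-3}{n-1}P_m$. For $n\le4$ the binomial coefficient is at most $m^{n-1}/(n-1)!$. Use the table for $m\le20$. For the remaining even $m$, use Lemma 5.1 and $\sum m^{-j}\le\frac12\int_{21}^\infty x^{-j}dx$. The result is
$$\Sigma_1\le0.05955,\quad \Sigma_2\le0.0867,\quad 0.1511\le\Sigma_3\le0.1592,\quad \Sigma_4\le0.4255. \tag{5.1}$$
We also write
$$J_n=\int\hat Da^{-n}=\Sigma_1+\dots+\Sigma_n,\qquad I_n=\int a^{-n}=1+J_1+\dots+J_n .$$

### 5.2 Bounds for $p<p_0$

Let $B_p$ be the generating function of non-backtracking walks. By [FH, Section 2.1], $\hat B_p=(1-p^2)/\mathcal Q$ with $\mathcal Q=1+19p^2-20p\hat D$. Hence, for $p\le p_0$,
$$\tau_p\le B_p\le B_{p_0}=cG,\qquad c=\tfrac{18}{19},\qquad \hat G=1/a .$$
Define the weighted triangle
$$X=\tfrac12\sum_x|x|^2\tau(x)\tau^{\star2}(x)=\int\hat\tau\,|\nabla\hat\tau|^2 .$$

**Lemma 5.2.** *There is $p_*<p_0$ with $\chi(p_*)=95$. On $[0,p_*]$, condition (A) holds and*
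$$h/\kappa\le0.0573,\quad h\le0.064,\quad \sqrt S\le0.586,\quad X\le0.156,\quad \tau^{\star3}(0)\le1.286,$$
$$(D\star\tau^{\star3})(0)\le0.260,\qquad (D\star\tau^{\star3})(x)\le0.145\quad(x\ne0).$$
*Moreover, the integral of $2h\,d\log\chi$ over $[0,p_*]$ is at most $0.365$.*

*Proof.* **Bounds on $h$.** A closed non-backtracking walk of positive length consists of a cyclically non-backtracking loop and a tail traversed twice. A tail of length $j\ge1$ can be attached in $18\cdot19^{j-1}$ ways. So $B_p(0)-1=\mathcal N\cdot(1-p^2)/(1-19p^2)$, that is,
$$\mathcal N=\frac{18p^2}{1-p^2}-1+(1-19p^2)\int\mathcal Q^{-1}.$$
At $p_0$ we have $\mathcal Q=\frac{20}{19}a$, $p\mathcal Q'=\mathcal Q-c$ and $p^2\mathcal Q''=\frac2{19}$. Differentiating and letting $p\uparrow p_0$ gives
$$\mathcal N=0.9I_1-0.95,\qquad p\mathcal N'=\tfrac{361}{3600}-I_1+0.81I_2,$$
$$p^2\mathcal N''=\tfrac{32851}{324000}+1.9I_1-3.51I_2+1.458I_3 .$$
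By (5.1), at $p_0$,
$$(p\mathcal N)'\le-0.13972+1.52\Sigma_1+0.81\Sigma_2\le0.02103<\tfrac2{95},$$
$$p(p\mathcal N)''\le-0.23005+0.494\Sigma_1+1.026\Sigma_2+1.458\Sigma_3\le0.1205 .$$

The series $(p\mathcal N)''$ has nonnegative coefficients and starts at order $p^3$. Also $p/p_0\le t$ for $t\le1$. Proposition 2.1(2) therefore gives, for $t<1$,
$$h/\kappa\le0.0573,\qquad h\le0.064\,t^3,\qquad \int_0^1h\,dt<\tfrac1{95}.$$
By (2.2), $1/\chi\le1-t+\int_0^1h\,dt$. This shows that $p_*$ exists and that $t\le\frac{96}{95}-1/\chi$ on $[0,p_*]$. So the last integral in the lemma is at most
$$0.128\int_{1/95}^1\Big(\frac{96}{95}-y\Big)^3\frac{dy}y\le0.128\cdot2.851<0.365 .$$

**Weighted diagrams.** Parseval's identity and $-\Delta\hat D=\hat D$ give, for $f=\tau$ or $f=B_p$,
$$\sum_x|x|^2f(x)(D\star f^{\star2})(x)=2\int\hat D\hat f\,|\nabla\hat f|^2+\frac13\int\hat D\hat f^3. \tag{5.2}$$
Integration by parts also gives $\int a^{-n-1}|\nabla\hat D|^2=J_n/n$ for $n\le4$. Limits $p\uparrow p_0$ are justified because $a^{-4}$ is integrable and $|\nabla\hat D|^2\le Ca$. Thus $X\le c^3J_4/4\le0.156$, and
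$$\begin{aligned}\sum_{x\ne0}(|x|^2-1)G(x)(D\star G^{\star2})(x)&=\tfrac12J_4-\tfrac43J_3+I_1J_2\\&=\tfrac12\Sigma_4-\tfrac56\Sigma_3+(\tfrac16+\Sigma_1)(\Sigma_1+\Sigma_2)\le0.12 .\end{aligned}$$
With $B_p$ in place of $G$, this sum is a power series with nonnegative coefficients and no terms of order below $p^3$. By Proposition 2.1(1),
$$W-h\le0.12\,\kappa c^3(p/p_0)^3\le0.114\,(p/p_0)^3\le\frac{2p}{(1-p)^2}=\lambda-1 .$$
The last inequality holds at $p_0$, where $\lambda-1>0.117$, and hence below $p_0$. This is (A).

**Unweighted diagrams.** We have $S\le c^4\Sigma_4$, $\tau^{\star3}(0)\le c^3I_3$ and $(D\star\tau^{\star3})(0)\le c^3J_3$.

For $x\ne0$, write $D\star G^{\star3}=\sum_n\binom{n+1}2D^{\star n}$. If $x$ has nonnegative coordinates, then $D^{\star n}(x+e_i+e_j)\le D^{\star n}(x)$, by reflection in the hyperplane bisecting these two points. This includes $i=j$. So only $\|x\|_1\in\{1,2\}$ needs checking.

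For $\|x\|_1=1$ the value is $\Sigma_3$. For $\|x\|_1=2$ it is at most $J_3-0.135\le0.1705$, because $D^{\star2}(x)\le0.005$ and $D^{\star n}(x)\le P_n$ for even $n$. Finally, $0.1705c^3<0.145$. ∎

## 6 Improvement of the bounds

This section proves Proposition 2.3. For $p\ge p_*$ put $\rho=\chi/95$, and let $t_*=t(p_*)$. Assume that, on an interval starting at $p_*$,
$$h\le0.1,\qquad W\le3\rho^{3/4}. \tag{6.1}$$
Both inequalities are strict at $p_*$ by Lemma 5.2. We show that (6.1) implies $h\le0.096$ and $W\le2.4\rho^{3/4}$. By continuity, (6.1) then holds on all of $[p_*,p_c)$.

**Step 1: the parameters.** By (2.2), $dt\le d\rho/(85.5\rho^2)$ and $\frac{94}{95}\le t_*<1$. Hence
$$t\le1+\tfrac1{85.5},\qquad 0.052\le p\le0.0533,\qquad \kappa\le1.11,\qquad 1.1\le\lambda\le1.12 .$$
Take $\ell=2h$ before $p_*$ and $\ell=\frac14$ afterwards. Then $\mathrm e^\Lambda\le\mathrm e^{0.365}\rho^{1/4}$. Condition (B) holds after $p_*$, since $0.05\cdot95\,\mathrm e^{-0.365}>3$. So Proposition 2.2 applies.

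**Step 2: the diagram $M$.** Let $1/\mu=1+\alpha\mathrm e^{-\sigma}$. Then (2.3) reads $\hat U\le\alpha\mu/(1-\mu\hat D)$ where $\hat D>0$. Using $\tau\le U$ and Lemma 5.1,
$$M\le\frac{P_4}2+\alpha^6\sum_{m\ge4}\binom{m+1}5\mu^{m+2}P_m\le\frac{P_4}2+\frac7{30}\,\frac{\alpha^6\mu^6}{1-\mu^2}\le\frac{P_4}2+\frac7{60}\alpha^5\mathrm e^\sigma .$$
As $\alpha^5\mathrm e^\sigma\ge95$, this is at most $0.117\alpha^5\mathrm e^\sigma$. By (2.4) and $\chi\le\mathrm e^\sigma$,
$$M\le0.77\,\rho^{5/4}\chi^3\mathrm e^{-2\sigma},\qquad\text{and so}\qquad \sqrt M\le8.56\,\rho^{9/8}. \tag{6.2}$$

**Step 3: improvement of $h$.** By (2.1) and the Cauchy–Schwarz inequality,
$$\dot S\le4\int\hat D^2\hat K\hat\tau^5\le4\int|\hat D|^3\hat\tau^5\le4\sqrt{SM}.$$
Thus $\sqrt S\le0.586+1.61(\rho^{1/8}-1)$. Squaring and integrating against $d\rho/(85.5\rho^2)$ over $[1,\infty)$ gives
$$\int_{t_*}^tS\,dt\le\frac1{85.5}\Big(0.586^2+\frac{2\cdot0.586\cdot1.61}7+\frac{1.61^2}{21}\Big)\le0.0087. \tag{6.3}$$
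So $3\int_{t_*}^t\kappa S\,dt\le0.029$. Proposition 2.1(3) now yields
$$h\le1.11\,(0.0573+0.029)<0.096 .$$

Since $\frac d{dp}(D\star\tau^{\star3})(x)\le60S$ for every $x$, Lemma 5.2 also gives (2.5). Applying $\tau\le\delta_0+\tilde\tau$ four times gives
$$(D\star\tau^{\star4})(0)\le80pS. \tag{6.4}$$
Hence $\tau^{\star3}(0)\le1.286+80\cdot0.0533\cdot0.029\le1.41$.

**Step 4: improvement of $W$.** Let $m_2=\sum_x|x|^2\tau(x)$. By (2.1), $\dot m_2\le2\chi m_2+\lambda\chi^2$. As $\chi\le\mathrm e^\sigma$, it follows that $m_2\le\mathrm e^{2\sigma}\int_0^t\lambda\,dt\le1.14\,\mathrm e^{2\sigma}$.

We have $\sum_x\sin^2(k\cdot x)\tau(x)=\frac12(\chi-\hat\tau(2k))\le\chi/2$. The Cauchy–Schwarz inequality and symmetry then bound every directional derivative of $\hat\tau$, and give $|\nabla\hat\tau|^2\le\chi m_2/20$.

Differentiate the $x$-space formula for $X$, insert (2.1), and apply Parseval's identity:
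$$\begin{aligned}2\dot X&\le\int\nabla(\hat K\hat\tau^2)\cdot\nabla\hat\tau^2+2\int\nabla\hat\tau\cdot\nabla(\hat K\hat\tau^3)\\&=10\int\hat K\hat\tau^2|\nabla\hat\tau|^2+\lambda\int\hat D\hat\tau^4 .\end{aligned}$$
Bound $\hat K\le|\hat D|$, and use Hölder's inequality for the measure $\hat\tau|\nabla\hat\tau|^2dk$. With (6.4), this gives
$$\dot X\le5X^{4/5}(M\chi m_2/20)^{1/5}+2.4S .$$

By (6.3), the initial value and the integrated last term total at most $0.177<0.71^5$. By (6.2), $(M\chi m_2/20)^{1/5}\le20.5\rho^{21/20}$. Integrating,
$$X^{1/5}\le0.71+4.8(\rho^{1/20}-1)\le\rho^{3/20}. \tag{6.5}$$
The last step uses $4.8y-4.09\le y^3$ for $y\ge0$. By Proposition 2.1(1), (5.2) and (2.5),
$$W\le1.11\,(2X+0.289/3)\le2.4\rho^{3/4}.$$
This closes the bootstrap.

**Step 5: finiteness of the square.** The first inequality in (6.5) shows that $W=O(\chi^{1/4})$. On the other hand, $\chi\mathrm e^{-\Lambda}\ge\chi^{3/4}$ for any $\ell\le\frac14$, and $2h\le0.192$. So (B) remains true if we lower $\ell$ to $0.195$ for all sufficiently large $\chi$.

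With this choice, $\alpha\le C\chi^{0.195}$. Also $\sigma\le\frac{10}9\log\chi$ by (2.2). Since $a\asymp|k|^2$, Proposition 2.2 gives
$$\int\hat\tau^5\le\int\hat U^5\le1+C\alpha^5(1+\sigma)\le C\chi^{0.98}.$$
Finally, $\frac d{dt}\int\hat\tau^4\le4\int\hat\tau^5$ and $dt\le C\,d\chi/\chi^2$. Hence $\int\hat\tau^4$ is bounded. ∎

## 7 The lace expansion

This section proves Proposition 2.4. Throughout, $\frac1{20}\le p<p_c$. By (2.5),
$$T:=\sup_x(\tilde\tau\star\tau^{\star2})(x)\le1.066\cdot0.289\le0.3081 .$$

### 7.1 Convergence

For a finite vertex set $A$, let $Q_A(o,x)=\tau(x-o)-\tau^A(o,x)$. This is the probability that $o$ is connected to $x$ *through* $A$, meaning that they are connected and all occupied paths between them meet $A$. Let $E'(o,x;A)$ be the event that this happens and that there is no directed pivotal bond $(u,u')$ for $o\leftrightarrow x$ with $o$ connected to $u$ through $A$.

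We recall two facts from [HS90]; see also [BCHSS, Sections 3–4] and [S, Chapter 10]. Both also hold when a bond is deleted from the lattice. First,
$$Q_A(o,x)=\mathbb P(E'(o,x;A))+p\sum_{(u,u')}\mathbb E\big[\mathbf 1_{E'(o,u;A)}\,\tau^{\tilde{\mathscr C}}(u',x)\big], \tag{7.1}$$
where $\tilde{\mathscr C}$ is the cluster of $o$ with $\{u,u'\}$ made vacant.

Second, on $E'(o,u;A)$ there are $z\in A$ and $v$ with bond-disjoint connections $ov,vz,vu,zu$. If moreover $z'\in\tilde{\mathscr C}$, then for some $z\in A$ there are bond-disjoint connections of one of the two forms
$$ov,\ vz,\ vw,\ wu,\ zu,\ wz'\qquad\text{or}\qquad ow,\ wy,\ yz,\ yu,\ zu,\ wz' .$$

We use the second fact only when $u\notin A$. Then $z\ne u$, so the line $zu$ is bounded by $\tilde\tau$. When $u\in A$, we use just the connection $ou$, or respectively the connections $ow,wu,wz'$. Define
$$\begin{aligned}\mathsf A(z,v;u)&=\delta_{z,v}\delta_{v,u}+\tau(z-v)\tau(u-v)\tilde\tau(u-z),\\ \mathsf B(z,v;w,u)&=\tau(z-v)\tau(w-v)\tau(u-w)\tilde\tau(u-z)+\delta_{v,w}\sum_y\tau(y-v)\mathsf A(z,y;u),\\ \mathsf L(w,u;z,v)&=\tau(z-w)\tilde\tau(v-u).\end{aligned}$$
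By BK,
$$\begin{aligned}\mathbb P(E'(o,u;A))&\le\sum_{z\in A}\sum_v\tau(v-o)\mathsf A(z,v;u),\\ \mathbb P(E'(o,u;A),\,z'\in\tilde{\mathscr C})&\le\sum_{z\in A}\sum_{v,w}\tau(v-o)\mathsf B(z,v;w,u)\tau(z'-w).\end{aligned}$$

Regard $\mathsf B$ and $\mathsf L$ as matrices indexed by pairs of vertices. We have $\sum_{z,v}\mathsf A(z,v;u)\le1+T$. The row sums of $\mathsf{LB}$ and the column sums of $\mathsf{BL}$ are at most
$$T^2+T(1+T)<\tfrac12 .$$
For the first term of $\mathsf B$, fix the displacement of the side of the square adjacent to $\mathsf L$. The other three sides sum to at most $T$, and the remaining three lines give another $T$. For the second term, $\mathsf L$ and the line $vy$ give $T$, and $\mathsf A$ gives $1+T$.

Now substitute $\tau^{\tilde{\mathscr C}}=\tau-Q_{\tilde{\mathscr C}}$ in (7.1) repeatedly. Since $Q_{\tilde{\mathscr C}}\le\tau$, the above bounds show that the remainder tends to zero. We obtain
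$$Q_A(o,\cdot)=\psi\star(\delta_0+\tilde\tau),\qquad |\psi(x)|\le\sum_{z\in A}\sum_v\tau(v-o)\sum_{N\ge0}[(\mathsf{BL})^N\mathsf A](z,v;x). \tag{7.2}$$
The function $\Psi(v)=\sum_{N,x}[(\mathsf{BL})^N\mathsf A](0,v;x)$ is symmetric, and
$$\sum_v\Psi(v)\le\frac{1+T}{1-T-2T^2}=\frac1{1-2T}\le2.61. \tag{7.3}$$
Taking $o=0$ and $A=\{0\}$ defines $\Pi=\psi$, with $\tau=\Pi\star(\delta_0+\tilde\tau)$.

### 7.2 The moment of order $5/2$

We use $\chi$ as the parameter. Let $\mu_{2j}=\sum_xx_1^{2j}\tau(x)$. By (2.1), (2.2) and symmetry,
$$\chi\frac{d\mu_{2j}}{d\chi}\le\frac{20}9\mu_{2j}+\frac{C_j}\chi\sum_{i,i'<j,\ i+i'\le j}\mu_{2i}\mu_{2i'}. \tag{7.4}$$
Thus $\mu_2\le C\chi^{20/9}$ and $\mu_4\le C\chi^{31/9}$. Hölder's inequality gives $\sum_x(1+|x|)^{5/2}\tau(x)\le C\chi^{91/36}$.

Iterate $\frac d{dp}\tau^{\star j}\le20jD\star\tau^{\star(j+1)}$ from $p=0$, and use $p_c-p\le C/\chi$ and $dp\le C\,d\chi/\chi^2$. For every $n\ge1$ and $p'\le p_c$ this gives
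$$\tau_{p'}\le\sum_{j<n}(20p'D)^{\star j}+C_n\int_1^\infty\chi^{-n-1}\,D^{\star n}\star\tau^{\star(n+1)}\,d\chi. \tag{7.5}$$

Take $n=4$ and $p'<p_c$. Since $\int\hat\tau^4\le C$ and $\hat\tau\le\chi$,
$$\sup_x(\tau^{\star4}\star\tau_{p'})(x)\le\|\hat\tau^4\|_{4/3}\|\hat\tau_{p'}\|_4\le C\chi .$$
Distributing the weight over the convolution factors in (7.5), we find
$$\sup_y\sum_x(1+|x|)^{5/2}\tau_{p'}(x)\tau_{p'}(x+y)\le C+C\int_1^\infty\chi^{-5+91/36+1}\,d\chi\le C. \tag{7.6}$$
The same bound follows with either factor replaced by $\tilde\tau$.

We have $\mathsf A(z,v;x)\le\mathsf B(z,v;x,x)$ and $\tau\le C\tilde\tau$. So (7.2) gives
$$|\Pi(x)|\le C\sum_{N\ge1}[\mathsf L(\mathsf{BL})^N](0,0;x,x).$$
Each diagram has a path from $0$ to $x$ of at most $2N+1$ lines, which crosses each $\mathsf B$ from $z$ to $u$ or from $v$ to $w$. At a cost polynomial in $N$, we move the weight $|x|^{5/2}$ onto one of these lines.

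The weighted diagram has the form $(\mathsf{LB})^i\,\mathsf M\,(\mathsf{BL})^j$ with $i+j\ge N-1$. Here $\mathsf M$ is either a weighted $\mathsf L$, or $\mathsf{LBL}$ with the weight in $\mathsf B$. By translation invariance, its sum over $x$ is at most
$$2^{-i-j}\sup_{w,u,z,v}\sum_x\mathsf M(w,u;z+x,v+x).$$
The supremum is bounded in each of the three cases:

- If the weight is in $\mathsf L$, the sum is the weighted bubble (7.6).
- If it is in the first term of $\mathsf B$, fix the displacements $z-v$ and $u-w$ inside $\mathsf B$. The other two sides form a weighted bubble, and the rest is at most $T^2$.
- If it is in the second term of $\mathsf B$, it lies on the line $zu$, which is bounded pointwise by (7.6). The rest is at most $T\sup_x(\tilde\tau\star\tau^{\star3})(x)\le C\int\hat\tau^4$.

Summing over $N$ proves Proposition 2.4(1).

### 7.3 Frequencies away from zero

Let $r=\hat\tau(k)/\chi$. All estimates in this subsection are uniform on $\{a\ge a_0\}$.

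**A first bound on $r$.** The inequality $\hat\phi(k)\le\hat\phi(0)\le h\chi^2$, with $\phi$ as in Section 4, gives $\dot{\hat\tau}\le0.1\chi^2+(\hat D+0.1)\hat\tau^2$. Hence
$$\chi\frac{dr}{d\chi}\le\frac{0.1+(\max(\hat D,0)+0.1)r^2}{0.9}-r. \tag{7.7}$$
If $\hat D\le\frac12$, the right side is at most $\frac19-\frac r3$, so $r\le\frac13+o(1)$ as $\chi\to\infty$. If $\hat D>\frac12$, then (2.3) gives $r=(1-q)/\hat D\le\frac12+o(1)$. The right side of (7.7) is uniformly negative for $r\in[0.14,0.6]$. So $r\le0.14$ for all large $\chi$.

**An expansion with one bond deleted.** Let $b=(0,e)$, and let $A$ satisfy $0\in A$ and $e\notin A$. Put $Q^b_A=g_e-\tau^A(e,\cdot)$, and apply (7.1) under $\mathbb P^b$ with $o=e$.

The factor $\tau^{\tilde{\mathscr C}}$ is unaffected by the deletion, because $e\in\tilde{\mathscr C}$. The two orientations of $b$ may be restored to the sum, because $E'(e,e;A)=\varnothing$ and $\tau^{\tilde{\mathscr C}}(e,\cdot)=0$. Therefore (7.2) holds for $Q_A^b$, with $\tau^b(e,v)$ in place of $\tau(v-o)$. In particular,
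$$|\hat Q^b_A(k)|\le(1+1.066\,\hat\tau(k))\sum_{z\in A}\sum_v\tau^b(e,z+v)\Psi(v). \tag{7.8}$$

We claim that
$$\sum_v\Psi(v)\sum_{w,z}\tau^b(0,w)\tau^b(w,z)\tau^b(e,z+v)\le0.174\cdot2.61\le0.455. \tag{7.9}$$
For $v\ne0$, bound the inner sum by $\tau^{\star3}(e-v)$, average over $e$ using the symmetry of $\Psi$, and apply (2.5). For $v=0$, note first that $\tau^b(0,e)\le\frac13\tau^{\star3}(e)\le0.1$. The three terms with two trivial lines then show that the inner sum is at most
$$\tau^{\star3}(e)-3\big(\tau(e)-\tau^b(0,e)\big)\le0.289-2.7p<0.174 .$$
With (7.3), this proves (7.9).

**Conclusion.** Write $\mathscr C=\mathscr C(0)$. In the notation of Section 3, conditioning on $\mathscr C$ gives
$$\begin{aligned}g_{0e}(y)&=\tau^b(0,e)\,g_e(y)+\mathbb E^b\big[\mathbf 1_{\{e\notin\mathscr C\}}Q^b_{\mathscr C}(y)\big],\\ \pi_b(x,y)&=(g_0-g_{0e})(x)\,g_e(y)-\mathbb E^b\big[\mathbf 1_{\{x\in\mathscr C,\,e\notin\mathscr C\}}Q^b_{\mathscr C}(y)\big].\end{aligned}$$
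By (7.8) and (7.9), the first identity yields $|\hat g_{0e}|\le0.1|\hat g_e|+0.486\hat\tau+1$. By (3.2), both $|\hat g_0|$ and $|\hat g_e|$ are at most $1.057\hat\tau+0.051|\hat g_{0e}|$. Together these give
$$|\hat g_{0e}|\le0.6\hat\tau+C,\qquad |\hat g_0|,\,|\hat g_e|\le1.09\hat\tau+C .$$

In the second identity, use (7.8), (7.9) and the tree-graph bound
$$\sum_x\mathbb P^b(x,z\in\mathscr C)\le\chi\sum_w\tau^b(0,w)\tau^b(w,z).$$
Since $\dot{\hat\tau}(k)=\frac\kappa{20}\sum_e\sum_{x,y}\mathrm e^{ik\cdot(y-x)}\pi_{(0,e)}(x,y)$, we obtain
$$\dot{\hat\tau}\le2.05\,\hat\tau^2+0.54\,\chi\hat\tau+C\chi,\qquad\text{so}\qquad \chi\frac{d\hat\tau}{d\chi}\le(2.3r+0.6)\hat\tau+C .$$
With $r\le0.14$ this gives $\hat\tau=O(\chi^{0.93})$, so $r\to0$. A second application gives $\hat\tau=O(\chi^{0.61})$, which is Proposition 2.4(2). ∎

## 8 Proof of related results

*Proof of Theorem 1.4.* Write $\hat\tau=\hat\Pi/F$ near $k=0$, with $F=1-20p\hat D\hat\Pi$. We have $F(0)=(1+20p\chi)^{-1}$. Both $\hat\Pi$ and $F$ have vanishing gradient at $0$ and bounded second derivatives. Hence $\mu_2\le C\chi^2$. Since $j+1>\frac{20}9$ for $j\ge2$, induction in (7.4) gives $\mu_{2j}\le C_j\chi^{j+1}$.

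Theorem 1.1 gives $\sup_x\tau^{\star6}(x)\le\int\hat\tau^6\le C\chi$. Distributing the weight $|x|^{10}$ over the convolution factors, we get
$$(D^{\star6}\star\tau^{\star7})(x)\le C\chi^2\min(1,\chi^5|x|^{-10}).$$
For $|x|>5$, (7.5) with $n=6$ now yields
$$\tau_{p_c}(x)\le C\int_1^\infty\chi^{-5}\min(1,\chi^5|x|^{-10})\,d\chi\le C|x|^{-8}.\qquad∎$$

*Proof of Corollary 1.5.* By [BR, Theorem 1.1], for each $d>6$ there is a function $f$ with the following property. If $\tau_p(x)\le C\max(1,|x|)^{2-d}$ for all $x$ and some $p<p_c$ with $\chi(p)\ge f(C)$, then $\tau_{p_c}(x)=(A+o(1))|x|^{2-d}$ for some $A>0$. Theorem 1.4 verifies this hypothesis for $p$ close to $p_c$. By [KN], the estimate $\tau_{p_c}(x)\asymp|x|^{2-d}$ in $d>6$ implies that the one-arm probability is of order $r^{-2}$. ∎
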